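\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{propn}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}
\newcommand{\BC}{\mathbb C}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BT}{\mathbb T}
\newcommand{\BF}{\mathbb F}
\newcommand{\CW}{\mathcal W}
\newcommand{\CO}{\mathcal O}
\newcommand{\CR}{\mathcal R}
\newcommand{\CB}{\mathcal B}
\newcommand{\CK}{\mathcal K}
\newcommand{\SH}{\mathsf H}
\newcommand{\su}{\mathsf u}
\newcommand{\sv}{\mathsf v}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fp}{\mathfrak p}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}

\title{Functional Relations for Cyclic Representations of Integrable Quantum Models and Algebraic Integrability of the Classical Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

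\begin{document}
\maketitle

\begin{abstract}
In \cite{N} the transfer matrix of the lattice sine-Gordon model was shown to have simple spectrum in general cyclic representations, with eigenvalues characterized by a functional equation. We study both properties for an arbitrary family of $N$ commuting and independent Laurent polynomials in $N$ Weyl pairs, assuming no $R$-matrix and no Lax operator. Simplicity holds for every such model. Functional relations do not. We prove that if, at almost all roots of unity of prime order $p$, the spectrum depends on only $N$ of the $2N$ parameters of the representation, then the classical limit is algebraically integrable: up to finite covers, its flows are linear on semi-abelian varieties. Algebraic integrability is equivalent to the validity of this property to first order in $p$. The property holds exactly when the quantization extends to compactified Liouville tori. The proof combines a congruence between the functional relations and the Hasse--Witt matrix with an algebraicity theorem of Bost.
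\end{abstract}

\tableofcontents

\section{Introduction}

Niccoli \cite{N}, extending his work with Teschner \cite{NT}, used Sklyanin's separation of variables to solve the spectral problem of the lattice sine-Gordon model in general cyclic representations. One of his stated purposes was to extract features of the solution that carry over to other integrable models. Two features stand out.

{\bf Simplicity and completeness}: A model is usually called integrable when it has as many commuting charges as degrees of freedom. It is stressed in \cite{N} that one should also require the charges to separate the states. This stronger property has been established model by model \cite{NT,N,GN}.

{\bf Functional relations}: At a root of unity of order $p$, the $p$-th powers of the Weyl generators take arbitrary nonzero values, so a representation on $N$ sites has $2N$ parameters. The functional equation equates polynomials in the eigenvalues with the coefficients of the trace of the averaged monodromy matrix. Hence only $N$ combinations of the $2N$ parameters affect the spectrum. The same reduction occurs in Chambers' formula for the Harper operator \cite{Ch}, in the $\tau_2$ and chiral Potts models \cite{BBP,Ta,Ba}, in the relativistic Toda chain \cite{PS}, and in the trigonometric Ruijsenaars--Schneider model \cite{Kor}. In each case it is derived from a Lax operator or from the explicit form of the charges.

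We ask which integrable models have these properties. For commuting Laurent polynomials in Weyl generators we prove the following.
\begin{itemize}
\item[i)] Every integrable model has simple spectrum in almost all cyclic representations, at all orders $p$ prime to a fixed integer (Theorem \ref{simple}). Functional relations of the expected degree are then automatically complete, in every cyclic representation (Corollary \ref{complete}).
\item[ii)] If the reduction from $2N$ to $N$ parameters holds at almost all primes, then the classical limit is algebraically integrable (Theorem \ref{main}). This is the main result. It follows from an equivalence: algebraic integrability holds if and only if the reduction holds to first order in $p$ (Theorem \ref{equiv}).
\item[iii)] If the Liouville tori compactify to abelian varieties and the quantum charges stay regular on the added divisors, then the reduction holds exactly at almost all primes (Theorem \ref{converse}).
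\end{itemize}
So the first feature is universal, while the second is confined to quantizations of systems solvable by abelian functions and their degenerations. The necessary condition ii) and the sufficient condition iii) do not coincide. Some quantum hypothesis is unavoidable in iii), because the classical limit alone does not decide the exact property (Appendix \ref{examples}).

\subsection{Methodological aim}

Separation of variables, fusion and the construction of $\mathsf Q$-operators all start from a Yang--Baxter algebra. They therefore cannot show that any structure is necessary for solvability. We use arithmetic instead. A root of unity $\zeta$ of prime order $p$ is $p$-adically close to $1$, so the model at $q=\zeta$ is a small deformation of the classical model reduced modulo $p$. We show that the first correction to the relation ``$\SH_i^p$ is central'' computes the $p$-th powers of the classical Hamiltonian vector fields. A theorem of Bost \cite{Bo} turns this information, known for almost all $p$, into a statement about the complex flows.

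Several ingredients have precedents. The classical system carried by the centre was studied in \cite{Ta,BBR} and formalized in \cite{LRS}. The $p$-th power operation on Hamiltonians in characteristic $p$ is treated in \cite{BK}, and the expansion in $\zeta-1$ is used in \cite{KS} to obtain $p$-curvatures. A characteristic $p$ counterpart of the functional relations is known for the Hitchin system \cite{BT}. The Hasse invariant appears in the Frobenius lifts constructed for the Euler top in \cite{BP}. Kontsevich proposed detecting Liouville integrability by reduction modulo $p$ \cite[\S5]{Ko}. Passing from closed one-forms to commutative algebraic groups in order to apply an arithmetic criterion goes back to the Chudnovskys and Andr\'e; see \cite{CL}. To our knowledge, no necessary condition of the kind ii) was known.

\subsection{Organization of the paper}

Section 2 defines the models and the two notions of solvability. Section 3 proves simplicity and completeness. Section 4 derives a normal form of the relations at prime order and its congruence with the Hasse--Witt matrix. Section 5 contains the main theorem and its partial converse. Appendix A adapts Bost's theorem to families. Appendix B compares four one-site models which show the role of the hypotheses.

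\section{Integrable quantum models on Weyl algebras}

\subsection{Definitions and first properties}

Let $\CW$ be the $\BC[q^{\pm1}]$-algebra with invertible generators $\su_n,\sv_n$, $1\le n\le N$, and relations
\begin{equation}
\su_n\sv_m=q^{\delta_{nm}}\sv_m\su_n,\qquad [\su_n,\su_m]=[\sv_n,\sv_m]=0 .
\end{equation}
The ordered monomials $\mathsf x^m$, $m\in\BZ^{2N}$, form a basis. At $q=1$ we obtain the functions on the torus $\BT=(\BC^*)^{2N}$, with coordinates $x=(u_1,v_1,\dots,u_N,v_N)$. The commutator divided by $q-1$ becomes the Poisson bracket $\{u_n,v_m\}=\delta_{nm}u_nv_m$ of the symplectic form
\begin{equation}
\Omega=\sum_n d\log u_n\wedge d\log v_n .
\end{equation}

\begin{defn}
An \emph{integrable model} is a family $\SH=(\SH_1,\dots,\SH_N)$ of commuting elements of $\CW$ whose classical limits $h_i=\SH_i|_{q=1}$ are algebraically independent.
\end{defn}

The charges of the sine-Gordon, $\tau_2$ and relativistic Toda chains are the standard examples.\footnote{The half-integer powers of $q$ in the Lax operator of \cite{N} disappear when $\su_n$ is rescaled by $q^{1/2}$.} We fix an integrable model, including the values of all its couplings, and a finitely generated field $K\subset\BC$ containing its coefficients.

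The vector fields $\xi_i=\{h_i,\cdot\,\}$ commute. Call $t\in\BC^N$ \emph{generic} if its coordinates are algebraically independent over $K$. For such $t$ the level set $h^{-1}(t)$ is smooth of dimension $N$, and the $\xi_i$ form a frame of its tangent bundle. We call its connected components the \emph{generic Liouville varieties}. They are all conjugate under automorphisms of $\BC$ over $K$, because $\BT$ is irreducible.

A semi-abelian variety is an algebraic group which is an extension of an abelian variety by a torus $(\BC^*)^r$.

\begin{defn}\label{aci}
The classical limit is \emph{algebraically integrable} if a generic Liouville variety admits an \'etale morphism to a semi-abelian variety under which the $\xi_i$ correspond to translation invariant vector fields.
\end{defn}

This is the usual notion \cite{AMV}, with finite covers and toric degenerations allowed. Both really occur for solvable models; see Appendix \ref{examples}.

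\subsection{Cyclic representations and functional relations}

Let $\zeta$ be a primitive root of unity of order $p>1$, and let $\CW_\zeta$ be the specialization of $\CW$ at $q=\zeta$. Its centre consists of the Laurent polynomials in the averages
\[
X=(U_1,V_1,\dots,U_N,V_N),\qquad U_n=\su_n^p,\quad V_n=\sv_n^p .
\]
Each value $X\in\BT$ defines one irreducible representation $\CR_X$, of dimension $p^N$, and the corresponding quotient of $\CW_\zeta$ is ${\rm End}(\CR_X)$. The joint spectrum, with algebraic multiplicities, is encoded in
\begin{equation}
\chi(s;X)=\det\nolimits_{\CR_X}(s_0+s_1\SH_1+\dots+s_N\SH_N).
\end{equation}
The coefficients of this polynomial in $s$ are Laurent polynomials in $X$.

\begin{defn}
The model is \emph{solvable at $\zeta$} if at most $N$ of the coefficients of $\chi$ are algebraically independent. Equivalently, the image of the map $X\mapsto\chi(\,\cdot\,;X)$ has dimension at most $N$.
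\end{defn}

This is a weak requirement. It follows from functional relations of any shape:

\begin{lem}\label{funrel}
Let $\varphi:\BC^N\to\BC^N$ be a polynomial map with finite fibres, and suppose that in $\CW_\zeta$
\begin{equation}\label{FR}
\varphi_i(\SH)=z_i(X),\qquad i=1,\dots,N,
\end{equation}
with $z_i$ central. Then the model is solvable at $\zeta$.
\end{lem}

\begin{proof}
The joint eigenvalues lie in the finite set $\varphi^{-1}(z(X))$. So $\chi$ takes finitely many values on each fibre of $z:\BT\to\BC^N$.
\end{proof}

We shall also use fractions. Let $k\subset\BC$ be a field containing $K(\zeta)$, and put $Z=k(X)$. The algebra $\CW_\zeta$ with coefficients in $k$ has no zero divisors. Inverting its nonzero central elements gives a division algebra $D$ of dimension $p^{2N}$ over its centre $Z$. Hence the subfield
\[
\CB=Z(\SH_1,\dots,\SH_N)\subset D
\]
has degree at most $p^N$ over $Z$. When the degree equals $p^N$, we have
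\begin{equation}\label{norm}
\chi(s;X)={\rm Norm}_{\CB/Z}(s_0+s_1\SH_1+\dots+s_N\SH_N).
\end{equation}
Indeed, both sides are monic in $s_0$, and the $p^N$-th power of each is the determinant of left multiplication on $D$. Throughout, $I=\{0,\dots,p-1\}^N$ and $\SH^a=\prod_i\SH_i^{a_i}$.

\section{Simplicity and completeness of the spectrum}

\subsection{Simplicity}

\begin{thm}\label{simple}
For every integrable model there is an integer $M\geq 1$ with the following property. If the order $p$ of $\zeta$ is prime to $M$, then for all $X$ outside a hypersurface of $\BT$ the operators $\SH_i$ have $p^N$ distinct joint eigenvalues in $\CR_X$.
\end{thm}

\begin{proof}
Order $\BZ^{2N}$ lexicographically. Every nonzero element of $\CW$ has a leading exponent, and leading exponents add under multiplication.

The monomials in $\SH$ are linearly independent over $\BC(q)$. Otherwise a relation, multiplied by a suitable element of $\BC(q)$, would specialize to a nontrivial relation among the $h_i$. By Gaussian elimination, the polynomials in $\SH$ of degree at most $n$ therefore have $\binom{n+N}{N}$ different leading exponents. These lie in a ball of radius $O(n)$, so for large $n$ they cannot all lie in a subspace of dimension $N-1$. Hence there are $f_1,\dots,f_N\in\BC[q^{\pm1}][\SH]$ with linearly independent leading exponents $m_1,\dots,m_N$.

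Let $M$ be a common multiple of a nonzero maximal minor of $(m_1,\dots,m_N)$ and of the orders of the roots of unity at which the leading coefficient of some $f_i$ vanishes. Let $p$ be prime to $M$, and take $k=\BC$. In $\CW_\zeta$ the products $f^a$, $a\in I$, have leading exponents $\sum a_im_i$, which are pairwise incongruent modulo $p$. Central elements have all their exponents in $p\BZ^{2N}$. So the $f^a$ are linearly independent over $Z$, and $[\CB:Z]=p^N$.

Some complex linear combination of the $\SH_i$ generates $\CB$ over $Z$. By \eqref{norm}, its characteristic polynomial in $\CR_X$ is the specialization of its minimal polynomial over $Z$. The discriminant of that polynomial is a nonzero Laurent polynomial in $X$.
\end{proof}

{\bf Remark 1.} The theorem holds at each fixed value of the couplings. It covers almost all unitary twists $|U_n|=|V_n|=1$, since a nonzero Laurent polynomial vanishes on a null set of the unit torus. The condition on $p$ is needed, as $\SH=\su^2$ shows for even $p$.

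\subsection{Completeness of the functional relations}

\begin{cor}\label{complete}
Let $p$ be prime to $M$, and suppose that \eqref{FR} holds with $\varphi$ a finite map of degree $p^N$. Then for every $X\in\BT$
\begin{equation}
\chi(s;X)=\prod_{t:\ \varphi(t)=z(X)}(s_0+s_1t_1+\dots+s_Nt_N),
\end{equation}
the solutions being counted with multiplicity. In particular every solution is a joint eigenvalue.
\end{cor}

\begin{proof}
A finite map $\BC^N\to\BC^N$ is flat, so the right side is a norm and depends polynomially on $z(X)$. For $X$ as in Theorem \ref{simple}, the $p^N$ distinct joint eigenvalues exhaust the fibre of $\varphi$. The two sides thus agree on a dense set.
\end{proof}

The question that remains is whether functional relations exist at all.

\section{Functional relations at roots of unity of prime order}

\subsection{Reduction modulo $p$}

Choose a finitely generated ring $R\subset\BC$ containing the coefficients of the model, and take for $K$ its field of fractions. After inverting an element, we may assume that $R$ is smooth over $\BZ$ and that some coefficient of a maximal minor of $(\pa h_i/\pa x_j)$ is a unit.

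A \emph{place} is a minimal prime ideal $\fp$ of $R$ over an odd prime number $p$. Each large $p$ has a finite, nonzero number of places. ``Almost all'' primes or places means all but finitely many. The ring $R_\fp$ is a discrete valuation ring with uniformizer $p$. We denote its residue field by $F$.

Let $\zeta$ have order $p$ and put $\pi=\zeta-1$. It satisfies the Eisenstein equation $p+\binom p2\pi+\dots+\pi^{p-1}=0$. So $\CO=R_\fp[\zeta]$ is a discrete valuation ring with uniformizer $\pi$, residue field $F$ and fraction field $k=K(\zeta)$, and
\begin{equation}\label{pi}
\pi^{p-1}\equiv-p\pmod{p\pi}.
\end{equation}
From now on $D$, $Z$ and $\CB$ are formed over this field $k$.

Give $\sum c_m\mathsf x^m$ the least of the valuations of the $c_m$. Modulo $\pi$ the Weyl algebra becomes the commutative domain $F[x^{\pm1}]$, so this defines a valuation on $D$. Let $\CO_D$ and $\CO_Z$ be the valuation rings of $D$ and $Z$. Their residue fields are
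\[
L=F(x),\qquad L_0=F(u_1^p,v_1^p,\dots,u_N^p,v_N^p).
\]
A bar denotes the residue. For $f,g\in\CO_D$,
\begin{equation}\label{bracket}
[f,g]\in\pi\CO_D,\qquad \overline{\pi^{-1}[f,g]}=\{\bar f,\bar g\}.
\end{equation}
This is clear for monomials, and follows in general by $\CO_Z$-bilinearity. We keep the notation $h_i,\xi_i$ for the reductions. By the choice of $R$, the $dh_i$ remain independent over $L$.

\begin{lem}\label{charp}\text{}
\begin{itemize}
\item[a)] The $h_i$ are algebraically independent over $F$, and the $\xi_i$ are linearly independent over $L$. The monomials $h^a$, $a\in I$, form a basis over $L_0$ of the subfield of $L$ annihilated by all the $\xi_i$.
\item[b)] Let $E\subset L$ be an algebraic extension of $F(h)$, and let $\Gamma(T)=\sum_{a\in I}b_aT^a$ with $b_a\in L_0$. Then $(\pa_j\Gamma)(h)\in E$ for all $j$ if and only if $b_a\in E$ for all $a\ne0$.
\end{itemize}
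\end{lem}

\begin{proof}
Choose $y_1,\dots,y_N$ among the coordinates so that the $dh_i,dy_i$ form a basis of $\Omega^1_{L/F}$. Then $L$ is finite and separable over $F(h,y)$, and the $h^ay^b$, $a,b\in I$, form a basis of $L$ over $L_0$. The derivations $\pa/\pa h_j$ and $\pa/\pa y_j$ extend to $L$ and annihilate $L_0$. The $\xi_i$ are independent because the bracket is nondegenerate. They annihilate the $h_j$, so they span the same space as the $\pa/\pa y_j$. This gives a).

In b), $E$ is separable over $F(h)$, so it is stable under the $\pa/\pa h_j$. If the first derivatives of $\Gamma$ at $h$ lie in $E$, then so does $(\pa^a\Gamma)(h)$ for every $a\neq0$. This element is $a!\,b_a$ plus an $F[h]$-linear combination of the $b_{a'}$ with $|a'|>|a|$. Since $a!\neq0$ in $F$, descending induction gives $b_a\in E$. The other implication is immediate.
\end{proof}

In particular, the valuation of a polynomial in $\SH$ with coefficients in $k$ is the least valuation of its coefficients. The residue field of $k(\SH)$ is therefore $F(h)$.

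\subsection{Normal form and Hasse--Witt matrix}

\begin{propn}\label{HW}
At every place, the $\SH^a$, $a\in I$, form a basis of $\CB$ over $Z$. There are unique $z_i,\gamma_{i,a}\in\CO_Z$ such that
\begin{equation}\label{normal}
\SH_i^p-p\sum_{a\in I\setminus\{0\}}\gamma_{i,a}\,\SH^a=z_i .
\end{equation}
Moreover, as derivations of $L$,
\begin{equation}\label{A}
\xi_i^p=\sum_jA_{ij}\,\xi_j,\qquad
A_{ij}=\delta_{ij}h_i^{p-1}-\sum_{a\neq0}\bar\gamma_{i,a}\frac{\pa h^a}{\pa h_j}.
\end{equation}
\end{propn}

\begin{proof}
By Lemma \ref{charp}a), the valuation of $\sum_{a\in I}c_a\SH^a$, with $c_a\in Z$, is the least valuation of the $c_a$. So the $\SH^a$ are independent, and they form a basis because $[\CB:Z]\le p^N$. Write $\SH_i^p=\sum_ac_{a}\SH^a$ with $c_a\in\CO_Z$. We commute both sides with an element $f\in\CO_D$.

Let $\ell$ be left multiplication by $\SH_i$, and let $\delta=\pi^{-1}[\SH_i,\cdot\,]$. These operators commute, $\delta$ reduces to $\xi_i$, and right multiplication by $\SH_i$ is $\ell-\pi\delta$. Since $p$ is odd, the binomial formula and \eqref{pi} give
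\begin{equation}\label{left}
[\SH_i^p,f]=\big(\ell^p-(\ell-\pi\delta)^p\big)f\equiv p\pi\,\big(\SH_i^{p-1}\delta f-\delta^pf\big)\pmod{p\pi^2}.
\end{equation}
If $c_a=0$ for all $a\ne0$, the left side vanishes and the proposition follows. Otherwise let $m$ be the least valuation of the $c_a$ with $a\ne0$, normalized so that $\pi$ has valuation one. Put $\Gamma(T)=\sum_{a\neq0}\overline{\pi^{-m}c_a}\;T^a$. By \eqref{bracket},
\begin{equation}\label{right}
\sum_ac_a[\SH^a,f]\equiv\pi^{m+1}\sum_j(\pa_j\Gamma)(h)\,\xi_j\bar f\pmod{\pi^{m+2}}.
\end{equation}
The polynomial $\Gamma$ is nonconstant and has degree less than $p$ in each variable, so some $\pa_j\Gamma$ is nonzero. By Lemma \ref{charp}a), the vector field in \eqref{right} is then nonzero. Comparison with \eqref{left} gives $m+1\ge p$. Thus $c_a=p\gamma_{i,a}$ with $\gamma_{i,a}\in\CO_Z$ for $a\neq0$. Dividing both commutators by $p\pi$ and taking residues gives \eqref{A}.
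\end{proof}

{\bf Remark 2.} When the Liouville tori are abelian varieties, $A$ describes the $p$-th power map on their Lie algebra. It is thus the Hasse--Witt matrix, up to duality conventions. Formula \eqref{A} says that the Jacobian matrix of the relations \eqref{normal}, divided by $p$, reduces to this matrix.

\section{Characterization of solvable models}

\subsection{Functional relations to first order}

Every integrable model satisfies relations \eqref{normal}, but their coefficients may vary along the Liouville varieties. The residues $\bar z_i=h_i^p$ never do. The next theorem decides when the same is true of the coefficients of order $p$.

\begin{thm}\label{equiv}
For an integrable model the following are equivalent.
\begin{itemize}
\item[a)] The classical limit is algebraically integrable.
\item[b)] At almost all places, all the $\bar\gamma_{i,a}$ are algebraic over $F(h_1,\dots,h_N)$.
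\end{itemize}
\end{thm}

Fix a generic Liouville variety $\Lambda\subset h^{-1}(t)$. Let $\omega_1,\dots,\omega_N$ be the one-forms on $\Lambda$ with $\omega_i(\xi_j)=\delta_{ij}$. They are closed, because the $\xi_j$ commute.

\begin{lem}\label{log}
The forms $\omega_i$ have at most logarithmic poles on a smooth projective compactification of $\Lambda$ with normal crossing boundary.
\end{lem}

\begin{proof}
By resolution of singularities, $\BT$ has a smooth projective compactification over $K$, with simple normal crossing boundary $\Delta$, on which $h$ extends to a morphism to $\mathbb P^N$. By generic smoothness, this morphism and its restrictions to the strata of $\Delta$ are smooth over a neighbourhood of $t$. So near each point of the fibre there are coordinates $(h_1,\dots,h_N,w_1,\dots,w_N)$ in which $\Delta$ is given by $w_1\cdots w_r=0$.

The functions $u_n,v_n$ are units outside $\Delta$, so $\Omega$ is logarithmic along $\Delta$. The same holds for its contraction with $\pa/\pa h_i$. Since $\Omega(\pa/\pa h_i,\xi_j)=\pa h_j/\pa h_i=\delta_{ij}$, this contraction restricts to $\omega_i$ on $\Lambda$.
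\end{proof}

We use two classical facts.

{\it Quasi-Albanese map} \cite{Ii,Fu}. A smooth connected complex quasi-projective variety $\Lambda$ has a morphism $\alpha:\Lambda\to G$ to a semi-abelian variety such that $\alpha^*$ is an isomorphism from the invariant one-forms on $G$ onto the logarithmic one-forms of $\Lambda$.

{\it Cartier operator} \cite{Ca}. On smooth varieties over an algebraically closed field of characteristic $p$, there is an operator $\mathcal C$ from closed one-forms to one-forms which commutes with pull-back and satisfies
\begin{equation}\label{cartier}
\big((\mathcal C\omega)(\theta)\big)^p=\omega(\theta^p)-\theta^{p-1}\big(\omega(\theta)\big)
\end{equation}
for every vector field $\theta$.

\begin{proof}[Proof of Theorem \ref{equiv}]
By \eqref{A} and Lemma \ref{charp}b), condition b) is equivalent to
\begin{itemize}
\item[b$'$)] at almost all places, all the $A_{ij}$ are algebraic over $F(h)$.
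\end{itemize}

{\it Spreading out.} Let $\alpha:\Lambda\to G$ be any morphism to a semi-abelian variety. Together with any finite set of points and forms, it is defined over a finitely generated ring $R'$ with $R[t]\subset R'\subset\BC$. After inverting an element of $R'$ we may assume the following.
\begin{itemize}
\item $S={\rm Spec}\,R'$ is smooth over $R[t]$.
\item $G$ is an extension of an abelian scheme over $S$ by a split torus.
\item $\Lambda$ is an open subscheme of $\{h=t\}\subset\BT_S$, smooth over $S$, with geometrically connected fibres framed by the $\xi_i$.
\end{itemize}
Let $\sigma$ be a geometric generic point of a component of $S\otimes\BF_p$. By flatness, $\sigma$ lies over the field $F(t)$ of some place. Almost every place occurs in this way, because the image of $S$ in ${\rm Spec}\,R[t]$ is open and nonempty. The fibre $\Lambda_\sigma$ is open in a geometric component of the generic fibre of $h$ over $F$. So its function field contains $L$, and an element of $L$ is constant on $\Lambda_\sigma$ exactly when it is algebraic over $F(h)$.

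{\it a) implies b$'$).} Spread out the \'etale map of Definition \ref{aci}. On $\Lambda_\sigma$ the $\xi_i$ are the pull-backs of a basis of invariant vector fields. The $p$-th power of an invariant field is invariant. So the $A_{ij}$ are constant on $\Lambda_\sigma$.

{\it b$'$) implies a).} Let $\alpha:\Lambda\to G$ be the quasi-Albanese map. By Lemma \ref{log}, $\omega_i=\alpha^*\eta_i$ for invariant forms $\eta_i$. Their common kernel $\fh\subset\Lie G$ has codimension $N$.

Since $\alpha^*$ is injective on invariant forms, the images of $d\alpha$ at finitely many points, translated to the origin, span $\Lie G$. Spread out these points along with the $\eta_i$. After shrinking $S$, the kernel $\fh$ is a subbundle of $\Lie G$, and $\alpha^*$ is injective on invariant forms in every fibre.

Let $\sigma$ be as above, with $p$ large. By b$'$) the $A_{ij}$ are constants on $\Lambda_\sigma$. Formula \eqref{cartier} with $\theta=\xi_i$ gives
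\[
\mathcal C\omega_j=\sum_iA_{ij}^{1/p}\,\omega_i .
\]
The form $\mathcal C\eta_j-\sum_iA_{ij}^{1/p}\eta_i$ is invariant, because $\mathcal C$ commutes with translations. Its pull-back vanishes, so it is zero. For an invariant field $\theta\in\fh_\sigma$, formula \eqref{cartier} now gives
\[
\eta_j(\theta^p)=\big((\mathcal C\eta_j)(\theta)\big)^p=0 .
\]
Thus $\fh_\sigma$ is closed under $p$-th powers.

By Lemma \ref{family} in Appendix \ref{bost}, the complex subspace $\fh$ is the Lie algebra of an algebraic subgroup $G'\subset G$. The quotient $G/G'$ is a semi-abelian variety of dimension $N$, and the $\eta_i$ descend to a basis of its invariant forms. They pull back to the coframe $\omega_i$. Hence $\Lambda\to G/G'$ is \'etale and sends the $\xi_i$ to invariant fields.
\end{proof}

\subsection{Algebraic integrability from functional relations}

\begin{thm}\label{main}
Suppose that, for almost every prime $p$, an integrable model is solvable at some root of unity of order $p$. Then its classical limit is algebraically integrable.
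\end{thm}

\begin{proof}
Take a place over such a prime. Let $Z_\chi\subset Z$ be the field generated over $k$ by the coefficients of $\chi$. It has transcendence degree at most $N$. The $\SH_i$ are algebraic over $Z_\chi$ by \eqref{norm}, and they are algebraically independent over $k$. So every element of $Z_\chi$ is algebraic over $k(\SH)$ inside the field $\CB$.

Let $\tr$ be the trace from $\CB$ to $Z$. Newton's identities for $\sum s_i\SH_i$ show that the trace of every monomial in $\SH$ lies in $Z_\chi$. The coefficients of $\SH_i^p=\sum_ac_a\SH^a$ solve the linear system
\[
\sum_{a\in I}c_a\tr(\SH^{a+b})=\tr(\SH_i^p\SH^b),\qquad b\in I .
\]
Its matrix is invertible, because $\CB/Z$ is separable. Hence all the $\gamma_{i,a}$ lie in $Z_\chi$.

So each $\gamma_{i,a}$ satisfies $P(\SH,\gamma_{i,a})=0$ for a nonzero polynomial $P$ over $k$. Rescale $P$ so that its coefficients lie in $\CO$ and one of them is a unit. Then $\bar P(h,\bar\gamma_{i,a})=0$ with $\bar P\ne0$. Since the $h_i$ are algebraically independent over $F$, the residue $\bar\gamma_{i,a}$ is algebraic over $F(h)$. Theorem \ref{equiv} applies.
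\end{proof}

{\bf Remark 3.} By Lemma \ref{funrel}, a model whose classical limit is not algebraically integrable has no relations \eqref{FR} at infinitely many primes. This is true for every commuting quantization of that limit in $\CW$. Its spectrum is nevertheless simple, by Theorem \ref{simple}.

\subsection{Reconstruction of the functional relations}

Let $O$ be a flat commutative $R$-algebra. A \emph{quantization} of ${\rm Spec}\,O$ is a $(q-1)$-adically complete $R[[q-1]]$-algebra, without $(q-1)$-torsion, whose quotient by $q-1$ is $O$. Its truncations are nilpotent extensions of $O$, so it restricts to affine open subsets by localization and completion. The Weyl algebra with coefficients in $R$ gives a quantization of $\BT_R$.

\begin{defn}\label{regular}
An integrable model is \emph{regular} if, for a suitable choice of $R$, the following exist.
\begin{itemize}
\item[a)] A smooth proper morphism $Y\to B$ with geometrically connected fibres, over a dense open set $B\subset{\rm Spec}\,R[t]$. It is birational over $B$ to $h:\BT_R\to{\rm Spec}\,R[t]$, and the $\xi_i$ extend to a frame of its vertical tangent bundle.
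\item[b)] Finitely many affine open sets ${\rm Spec}\,O_\nu\subset Y$, covering the generic fibre up to codimension two, with quantizations $\CW_\nu$. Each $\CW_\nu$ is identified with the quantization of $\BT_R$ over some common dense affine open set, in such a way that all the $\SH_i$ belong to $\CW_\nu$.
\end{itemize}
\end{defn}

Condition a) says that the Liouville varieties compactify to abelian varieties with linear flows. Condition b) requires no compatibility between different charts. It holds, for example, if the charts are tori reached by quantum cluster mutations and the $\SH_i$ remain Laurent polynomials in each of them.

\begin{thm}\label{converse}
A regular model is solvable at all roots of unity of sufficiently large prime order.
\end{thm}

\begin{proof}
We discard finitely many places. At the others, $B$ and the common open sets have nonempty reductions, and the charts still cover the fibre $Y_{F(h)}$ up to codimension two. Fix such a place. For each $m$, setting $q=\zeta$ gives a homomorphism
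\[
\CW_\nu\otimes\CO/\pi^m\longrightarrow\CO_D/\pi^m .
\]
Both sides are flat over $\CO/\pi^m$, and on each graded piece of the $\pi$-adic filtration the map is the inclusion $O_\nu\otimes F\subset L$. Therefore:
\begin{itemize}
\item[$(*)$] if $\pi^{m-1}g$, with $g\in\CO_D$, lies in the image, then $\bar g\in O_\nu\otimes F$.
\end{itemize}

{\it Construction of central functions of $\SH$.} Let $\CO_\SH$ be the valuation ring of $k(\SH)$, and fix $i$. We construct $g_1,g_2,\ldots\in\CO_\SH$ with
\[
g_n\in\CO_Z+\pi^n\CO_D,\qquad g_{n+1}\equiv g_n\pmod{\pi^n},
\]
starting from $g_1=\SH_i^p$. Given $g_n$, write $g_n=c+\pi^nb$ with $c\in\CO_Z$ and $b\in\CO_D$. Put $\theta=\{\bar b,\cdot\,\}$. By \eqref{bracket},
\[
[g_n,f]\equiv\pi^{n+1}\theta\bar f\pmod{\pi^{n+2}},\qquad f\in\CO_D .
\]
Since $g_n$ commutes with the $\SH_j$, we have $\xi_j\bar b=0$. By Lemma \ref{charp}a), $\bar b=\Gamma(h)$ with $\Gamma=\sum_{a\in I}b_aT^a$ and $b_a\in L_0$. Thus $\theta=\sum_j(\pa_j\Gamma)(h)\,\xi_j$.

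We claim that $\theta$ is regular on $Y_{F(h)}$. Write $g_n=P/Q$ with $P,Q\in\CO[\SH]$ and $\bar Q\neq0$. Then
\[
Q\,[g_n,f]\,Q=PfQ-QfP .
\]
If $f$ comes from $\CW_\nu\otimes\CO/\pi^{n+2}$, so does the right side. By $(*)$, the derivation $\bar Q^{\,2}\theta$ preserves $O_\nu\otimes F$. As $\bar Q$ is a nonzero element of $F(h)$, the field $\theta$ is regular on each chart of $Y_{F(h)}$. It extends across the remaining set of codimension at least two, which proves the claim.

The coefficients $(\pa_j\Gamma)(h)$ of $\theta$ in the frame $\xi_j$ are then regular functions on a smooth, proper, geometrically connected variety over $F(h)$. So they lie in $F(h)$. Lemma \ref{charp}b) gives $\bar b-b_0\in F(h)$. Lift this element to $r\in\CO_\SH$ and put $g_{n+1}=g_n-\pi^nr$. Since $b_0\in L_0$ lifts to $\CO_Z$, the induction continues.

Denote completions by hats, and let $\CK\subset\widehat D$ be the closure of $k(\SH)$. The sequence converges to an element
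\[
\varphi_i\in\CK\cap\widehat Z,\qquad\bar\varphi_i=h_i^p .
\]

{\it Solvability.} Let $\CK_0\subset\CK\cap\widehat Z$ be the closure of $k(\varphi_1,\dots,\varphi_N)$. The complete fields $\CK_0$ and $\CK$ both have uniformizer $\pi$. Their residue fields are $F(h_1^p,\dots,h_N^p)$ and $F(h)$. By successive approximation, the $\SH^a$, $a\in I$, form a basis of $\CK$ over $\CK_0$.

These monomials are also independent over $\widehat Z$. So the matrix of multiplication by $\SH_i$ on $\CB$ in this basis has its entries in $\CK_0$. By \eqref{norm}, the coefficients of $\chi$ lie in $\CK_0$.

The $2N$ derivations $X_j\pa/\pa X_j$ of $Z$ do not decrease the valuation, so they extend continuously to $\widehat Z$. The gradient of any element of $k(\varphi_1,\dots,\varphi_N)$ lies in the $\widehat Z$-span of the $N$ gradients of the $\varphi_i$. This span is closed, so it also contains the gradients of all elements of $\CK_0$. The Jacobian matrix of the coefficients of $\chi$ therefore has rank at most $N$. In characteristic zero, this means that at most $N$ of them are algebraically independent.
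\end{proof}

\appendix

\section{Bost's theorem in families}\label{bost}

We use the following result, which is \cite[Theorem 2.3]{Bo}; see also \cite[Th\'eor\`eme 2.4]{CL}.

\medskip\noindent
{\it Let $J$ be an algebraic group over a number field, and let $\fh$ be a Lie subalgebra of $\Lie J$ defined over that field. If the reduction of $\fh$ at almost every prime is closed under $p$-th powers, then $\fh$ is the Lie algebra of an algebraic subgroup of $J$.}

\medskip
Generic Liouville varieties are not defined over number fields, so we apply this result to groups of jets.

\begin{lem}\label{family}
Let $S$ be an integral affine scheme, smooth over $\BZ$. Let $G\to S$ be an extension of an abelian scheme by a split torus, and let $\fh\subset\Lie G$ be a subbundle. Suppose that, for almost all $p$, $\fh$ is closed under $p$-th powers at every generic point of $S\otimes\BF_p$. Then, at every complex point $s$ over the generic point of $S$, the space $\fh_s$ is the Lie algebra of an algebraic subgroup of $G_s$.
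\end{lem}

\begin{proof}
Since $G$ is commutative, the map $\fh\to\Lie G/\fh$ given by $\theta\mapsto\theta^p$ over $S\otimes\BF_p$ is additive and $p$-linear. The scheme $S\otimes\BF_p$ is reduced, so for almost all $p$ this map vanishes identically. It then vanishes after every base change.

Choose a point $s_0$ of $S$ with values in a number field $k_0\subset\BC$. Let $B_n=k_0[\epsilon_1,\dots,\epsilon_d]/(\epsilon)^{n+1}$ be the ring of $n$-jets of functions on $S\otimes k_0$ at $s_0$. Let $J_n$ be the Weil restriction of $G\otimes B_n$ to $k_0$, that is, the group of $n$-jets of sections of $G$. It is a connected commutative algebraic group, and an extension of $G_{s_0}$ by a vector group.

The Lie algebra of $J_n$ is $\Lie G\otimes B_n$, and after reduction at almost every prime this identification respects $p$-th powers. By the first paragraph, Bost's theorem applies. We obtain a connected subgroup $J_n'\subset J_n$ with Lie algebra $\fh\otimes B_n$. Its image in $G_{s_0}$ is the connected subgroup $G'$ with Lie algebra $\fh_{s_0}$, which does not depend on $n$. The kernel of $J_n'\to G'$ is an algebraic subgroup of a vector group, so it is a vector group.

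A \emph{period} of a connected commutative complex group is an element of the kernel of its exponential map. The periods form its fundamental group. So the maps $J_n\to G_{s_0}$ and $J'_n\to G'$ induce bijections on periods.

Let $\varpi$ be a period of $G'$. It extends uniquely to a holomorphic family $\varpi(s)$ of periods of $G_s$ for $s$ near $s_0$. The $n$-jet of this family is the unique period of $J_n$ above $\varpi$. It is therefore a period of $J_n'$, and lies in the complexification of $\fh\otimes B_n$. As this holds for all $n$,
\begin{equation}\label{periods}
\varpi(s)\in\fh_s\qquad\text{for all $s$ near $s_0$.}
\end{equation}

Let $T'$ be the maximal torus of $G'$. It is a subtorus of the split torus of $G$, so it extends over $S$. Its Lie algebra is spanned by its periods, so $\Lie T'\subset\fh_s$ by \eqref{periods}. The quotient $G'/T'$ is an abelian variety, so the periods of $G'$ span $\fh_{s_0}/\Lie T'$ over $\mathbb R$. By \eqref{periods} and continuity, their continuations span $\fh_s/\Lie T'$ over $\mathbb R$ for $s$ near $s_0$.

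The image of $\exp\fh_s$ in $G_s/T'$ is thus a compact complex subgroup. It is algebraic by Chow's theorem, and its inverse image in $G_s$ has Lie algebra $\fh_s$. Finally, the complex points over the generic point of $S$ are dense in $S(\BC)$, and they are all conjugate under automorphisms of $\BC$. So the conclusion holds at each of them.
\end{proof}

\section{Comparison of four one-site models}\label{examples}

Here $N=1$ and $p$ is an odd prime.

\subsection{A regular model}

Let $\SH=\su+\su^{-1}+\sv+\sv^{-1}$ be the Harper operator. The generic level curve is an elliptic curve with four points removed, and $\omega$ is its invariant form. The elements $\mathsf y=\su+\sv$ and $\mathsf w=\su^{-1}\sv$ satisfy $\mathsf y\mathsf w=q\mathsf w\mathsf y$, and
\[
\SH=\mathsf y+\mathsf w^{-1}(1+\mathsf w)^2\,\mathsf y^{-1}.
\]
The torus with coordinates $(y,w)$ contains one of the missing points, namely $w=-1$, $y=t$. The symmetry $(\su,\sv)\mapsto(\sv,\su^{-1})$ supplies charts for the other three. So the model is regular, and Theorem \ref{converse} agrees with Chambers' formula.

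For $p=3$ that formula reads $\SH^3-6\SH=U+U^{-1}+V+V^{-1}$. Proposition \ref{HW} then gives $\xi^3=(h^2-2)\xi$ modulo $3$, which can be checked directly.

\subsection{Finite covers and tori are needed}

Let $\SH=\su^2+\sv$. The $q$-binomial formula gives $\SH^p=U^2+V$, so the model is solvable. The map $\alpha=u^2/v$ from the level curve to $\BC^*$ is \'etale of degree two, and $\xi\alpha=-2t\alpha$. The solutions $u=\sqrt{t\alpha/(1+\alpha)}$ are two-valued functions of time. So in Theorem \ref{main} the \'etale map cannot be required to be an open embedding. Nor can its target be required to be compact, since the level curve is rational.

\subsection{A model that is not algebraically integrable}

Let $\SH=\su^2+\su+\sv$. The level curve is again rational, with
\[
\omega=\frac{du}{u\,(u^2+u-t)} .
\]
Algebraic integrability would make $\omega$ a constant multiple of some $d\log\alpha$, so its residues would have rational ratios. For generic $t$ they do not. By Theorem \ref{main}, this model fails to be solvable at infinitely many primes.

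\subsection{The classical limit does not decide exact solvability}

Let $\SH=\su+\su^{-1}+\sv+\sv^{-1}+(q-1)\su^2$. Its classical limit is that of the Harper operator, so both conditions of Theorem \ref{equiv} hold. Only central monomials contribute to traces in $\CR_X$. With $n=(p+1)/2$ we find
\[
\tr\SH^n=pn(\zeta-1)^{n-1}U+{\rm const},\qquad \tr\SH^p=p(V+V^{-1})+f(U),
\]
for some Laurent polynomial $f$. These two functions are algebraically independent, so the model is not solvable at any odd prime. Hence condition b) of Definition \ref{regular} cannot be dropped from Theorem \ref{converse}.

\end{document}
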